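\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\HS}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Stable Manifolds]{Stable Manifolds for Cubic Schr\"odinger Solitons on $\HS^2$ and $\HS^3$}
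\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every ground state of the cubic Schr\"odinger equation on $\HS^2$ or $\HS^3$ is asymptotically stable on a manifold of codimension one, with no symmetry or spectral assumptions, as conjectured by Borthwick and Marzuola.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns solutions near a soliton of the focusing cubic equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+|u|^2u=0\quad\text{on }\HS^{n+1},\qquad n=1,2.
\end{equation}
Borthwick and Marzuola \cite[Conjecture 4]{BM} conjectured that the soliton has a codimension-one manifold of stable perturbations, tied to an unstable direction of the linearized operator. We prove this for every frequency and for general perturbations in $H^1$.

Set $k=n/2$ and $A=-\Delta-k^2$, so that $A$ has spectrum $[0,\infty)$. For $\mu>0$, a \emph{ground state} is a positive radial minimizer $Q$ of $\ip{(A+\mu)u,u}/\norm{u}_4^2$, normalized by
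\[
(A+\mu)Q=Q^3 .
\]
It gives the standing wave $e^{i\omega t}Q$, where $\omega=\mu-k^2$. Ground states exist, and they are unique except possibly when $n=1$ and $\mu<1/36$ \cite{MS,CM}. We fix any one of them. With $T=Q^2$, the linearized equation is $\partial_t\eta=\cL\eta$, where
\begin{gather*}
\cL(\eta_1+i\eta_2)=L_-\eta_2-iL_+\eta_1,\\
L_-=A+\mu-T,\qquad L_+=A+\mu-3T .
\end{gather*}
This is the matrix operator of \cite{BM} in real form.

\begin{theorem}\label{thm:spec}
Let $n\in\{1,2\}$ and $\mu>0$.

\textup{(i)} The kernel of $L_+$ consists of the derivatives of $Q$ along Killing fields, so $Q$ lies on a smooth branch $Q_\mu$. We have $\partial_\mu\norm{Q_\mu}_2^2<0$, and $\cL$ has a pair of real eigenvalues $\pm\nu\neq0$.

\textup{(ii)} The operator $\cL$ has no internal modes, and no eigenvalues or resonances at the thresholds or inside the continuous spectrum. That is, for $\lambda>0$ and $R(\zeta)=(A-\zeta)^{-1}$, the system
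\begin{equation}\label{LS}
a=R(\lambda-\mu\pm i0)\,T(2a+b),\qquad b=R(-\lambda-\mu)\,T(a+2b)
\end{equation}
has no nonzero solution in $L^4$.
\end{theorem}

In particular, the spectral hypothesis of \cite[Theorem 3]{BM} holds for these solitons.

For an isometry $g$ write $\pi_gu=u\circ g^{-1}$, and let $\cO=\{e^{i\theta}\pi_gQ\}$. We call a solution \emph{$\delta$-trapped} on a time interval if it stays within $H^1$-distance $\delta$ of $\cO$ there. The energy norm $\norm{u}_\cE=\norm{A^{1/2}u}_2$ controls $\norm{u}_q$ for $2<q\leq6$ \cite{MS}.

\begin{theorem}\label{thm:as}
For $\delta$ small, every solution of \eqref{nls} that is $\delta$-trapped on $[0,\infty)$ has the form
\[
u(t)=e^{i\theta(t)}Q_{\mu_+}\bigl(d(\cdot,\gamma(t))\bigr)+e^{it\Delta}u_++o_\cE(1)\qquad\text{as }t\to\infty .
\]
Here $u_+\in H^1$, $|\mu_+-\mu|\lesssim\delta$, $\dot\theta\to\mu_+-k^2$ and $|\dot\gamma|\to0$. If $u$ is even about the origin, then $\gamma$ is constant and the remainder tends to zero in $H^1$.
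\end{theorem}

Let $Z_+$ be the eigenfunction of $\cL$ for $\nu>0$, and let $\lambda_+$ be the dual functional, defined in Section \ref{sec:man}.

\begin{theorem}\label{thm:man}
For $\delta$ small there are $\eps>0$ and a Lipschitz function $\mathsf a$ on $\{z\in H^1:\lambda_+(z)=0,\ \norm z_{H^1}<\eps\}$, with $\mathsf a(0)=0$, such that the following holds. For $z$ in this set and $|a|\leq2\eps$, the solution with data $Q+z+aZ_+$ is $\delta$-trapped on $[0,\infty)$ if and only if $a=\mathsf a(z)$.
\end{theorem}

Equation \eqref{nls} has no Galilean symmetry. A soliton can be set in slow motion along a geodesic, but there is no boost that removes this motion, and the error it creates need not be integrable in time. Theorem \ref{thm:as} therefore requires a proof that the soliton slows down. Call a global solution, bounded in $H^1$, \emph{non-radiating} if $e^{-it\Delta}u(t)\wto0$ as $t\to\pm\infty$.

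\begin{theorem}\label{thm:liou}
For $\delta$ small, every non-radiating solution that is $\delta$-trapped on $\RR$ is a standing wave $e^{i\theta+i(\mu_*-k^2)t}\pi_gQ_{\mu_*}$, with $\theta$, $\mu_*$ and $g$ constant.
\end{theorem}

\begin{remark}
Without symmetry we do not prove that the remainder in Theorem \ref{thm:as} tends to zero in $L^2$; the norm $\cE$ does not detect mass at the bottom of the spectrum. The last sentence of \cite[Conjecture 4]{BM}, on orbitally stable states for general nonlinearities, is not addressed here.
\end{remark}

For the cubic equation on $\RR^3$, the stable manifold is due to Schlag \cite{Sch}; see also \cite{Bec2,NS}. The spectral conditions needed there were verified by Costin, Huang and Schlag \cite{CHS} and by Li and Yang \cite{LY1,LY2}, with computer assistance. We use the radial result of \cite{CHS} for $\HS^3$, through a comparison theorem. The case of $\HS^2$ is treated directly. It has no Euclidean analogue, since the cubic equation on $\RR^2$ is mass-critical and its soliton has no unstable eigenvalue. Embedded eigenvalues were excluded on $\RR$ by Collot, Germain and Pacherie \cite{CGP}, and for power nonlinearities on $\RR^d$ by Kim \cite{Kim}. Our treatment of them is a variant of their positivity arguments.

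On hyperbolic space, nondegeneracy was studied by Ganguly and Sandeep \cite{GS}. Banica and Duyckaerts \cite{BD} proved that these ground states are orbitally unstable, and Goel and Gupta \cite{GG} studied the mass along the branch in dimension at least three. The reduction of asymptotic stability to a Liouville theorem follows Martel and Merle \cite{MM}. Pairing past and future Duhamel integrals follows Tao \cite{Tao}, and the use of Wiener's lemma for moving potentials follows Beceanu \cite{Bec1}.

Section \ref{sec:free} contains the free estimates. Pointwise inequalities for $Q$ are proved in Section \ref{sec:gs} and turned into operator inequalities in Section \ref{sec:scalar}. These give Theorem \ref{thm:spec} in Section \ref{sec:spec}. After a linear estimate in Section \ref{sec:mod}, we prove Theorems \ref{thm:liou}, \ref{thm:as} and \ref{thm:man} in Sections \ref{sec:liou}, \ref{sec:as} and \ref{sec:man}.

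\section{Weighted estimates for the free Laplacian in $\HS^{n+1}$}\label{sec:free}

Let $r$ be the distance to the origin. Fix $q\in(2,4)$ so close to $2$ that $e^{-(k+\sqrt\mu/2)r}\in L^{q'}$, and set
\[
\cY=L^q\cap L^4,\qquad \cY'=L^{q'}+L^{4/3},\qquad D(t)=\min(|t|^{-3/4},|t|^{-3/2}).
\]
We use the standard subcritical theory \cite{Ban,AP,BD}. The flow is smooth on $H^1$ and solutions are unique in $L^\infty_tH^1$. For solutions bounded in $H^1$ and $|I|\leq1$, there is $c>0$ with
\begin{equation}\label{short}
\Bigl\lVert\int_Ie^{-is\Delta}|u|^2u\,ds\Bigr\rVert_{H^1}\lesssim|I|^c .
\end{equation}

\begin{lemma}\label{lem:disp}
If $\varphi$ is real with a small enough Lipschitz constant, then as operators $\cY'\to\cY$,
\[
\norm{e^\varphi e^{it\Delta}e^{-\varphi}}\lesssim D(t),\qquad
\norm{e^\varphi Ae^{it\Delta}e^{-\varphi}}\lesssim_\eps|t|^{-5/2}\quad(|t|\geq\eps).
\]
\end{lemma}

\begin{proof}
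By \cite{Ban}, the kernel of $e^{-itA}$ is a constant times
\[
t^{-3/2}\frac{re^{ir^2/4t}}{\sinh r}\quad(n=2),\qquad
t^{-3/2}\int_r^\infty\frac{\rho\,e^{i\rho^2/4t}\,d\rho}{\sqrt{\cosh\rho-\cosh r}}\quad(n=1).
\]
For $|t|\geq\eps$, the kernel and its $t$-derivative are bounded by $(1+r)^3e^{-kr}$ times $C_\eps|t|^{-3/2}$ and $C_\eps|t|^{-5/2}$ respectively. By the Kunze--Stein inequality, convolution with $e^{-(k-\beta)r}$ maps $\cY'$ to $\cY$ for small $\beta$; see \cite[\S3]{AP}. This proves both bounds for $|t|\geq\eps$.

For $|t|\leq1$, the same reference bounds the kernel by $|t|^{-(n+1)/2}e^{-kr/2}$. It also bounds the norm $L^{q_1'}\to L^{q_2}$ by $|t|^{-(n+1)\max(1/2-1/q_i)}$ for $q_1,q_2>2$. The first gives a weighted $L^1\to L^\infty$ bound, and Stein interpolation with the second completes the proof.
\end{proof}

The next lemma says that a wave which does not radiate, and decays exponentially in time, is as localized as its source. We use horospherical coordinates, with metric $d\rho^2+e^{2\rho}|dz|^2$. The norms are those of $L^2(\RR\times\HS^{n+1})$.

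\begin{lemma}\label{lem:pw}
Let $U\in L^\infty_tH^1$ be supported in $\{\rho\geq0\}$, with $(i\partial_t+\Delta)U=F$ and $e^{-it\Delta}U(t)\wto0$ as $t\to\pm\infty$. Suppose $e^{\eps|t|}F\in L^2$ for some $\eps>0$. Then for $0<\sigma'<\sigma$,
\[
\norm{e^{\sigma'\rho}U}+\norm{e^{\sigma'\rho}\nabla U}\leq C\norm{e^{\sigma\rho}F},
\]
where $C$ depends only on $\sigma$ and $\sigma'$.
\end{lemma}

\begin{proof}
Take $\sigma'<\sigma_1<\sigma_2<\sigma_3<\sigma$, and assume the right side is finite. Duhamel's formula from $\pm\infty$ shows that $\norm{U(t)}_2$ decays exponentially. By H\"older's inequality, $e^{\eps'|t|+\sigma_3\rho}F\in L^2$ for some $\eps'>0$. The Fourier transform $w$ of $e^{ik^2t+k\rho}U$ in $(t,z)$ solves
\[
-w''+(V+\zeta)w=f,\qquad V=e^{-2\rho}|\xi|^2 .
\]
For almost every $\xi$, both $w$ and $e^{\sigma_3\rho}f$ are analytic in a strip around the real $\zeta$-axis, with values in $L^2(d\rho)$.

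For $\re\sqrt\zeta<\sigma_3$, Volterra iteration from $\rho=+\infty$ gives a solution that decays like $e^{-\sigma_3\rho}$ and is analytic in $\zeta$. It equals $w$ for $\zeta<0$, because there the homogeneous equation has no solution in $L^2$ near $+\infty$. By analyticity it equals $w$ for all real $\zeta\leq\sigma_1^2$.

For such $\zeta$ we therefore have $\tilde w=e^{\sigma_2\rho}w\in H^2$. With $P=-\partial_\rho^2+V+\zeta-\sigma_2^2$, integration by parts as in \cite{FH} gives
\begin{gather*}
\norm{e^{\sigma_2\rho}f}^2=\norm{P\tilde w}^2+4\sigma_2^2\norm{\tilde w'}^2+4\sigma_2\norm{V^{1/2}\tilde w}^2,\\
(\sigma_2^2-\zeta)\norm{\tilde w}^2=\norm{\tilde w'}^2+\norm{V^{1/2}\tilde w}^2-\ip{P\tilde w,\tilde w}.
\end{gather*}
These bound $\tilde w$, $\tilde w'$ and $V^{1/2}\tilde w$ uniformly. For $\zeta>\sigma_1^2$, the same bounds with weight $e^{\sigma'\rho}$ follow by pairing the equation with truncations of $e^{2\sigma'\rho}w$. Now use Plancherel's theorem.
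\end{proof}

\section{Ground state estimates}\label{sec:gs}

In Sections \ref{sec:gs}--\ref{sec:spec} a prime denotes $\partial_r$, and
\begin{gather*}
S=\sinh r,\quad x=\cosh r,\quad c=\coth r,\\
\tau=\tanh r,\quad \sigma=x^{-2},\quad \vartheta=\tanh(r/2).
\end{gather*}
A superscript $(\ell)$, or a subscript $\ell$ on $A$, denotes restriction to spherical harmonics of degree $\ell$. Thus $A_\ell=A_0+\ell(\ell+n-1)/S^2$.

We recall that $Q'<0$ and that $S^kQ\sim Ce^{-\sqrt\mu r}$. The operator $L_-$ is nonnegative with kernel spanned by $Q$. Since $Q$ is a minimizer, $L_+$ has exactly one negative eigenvalue. Since $L_+^{(1)}Q'=0$, we have $L_+^{(1)}\geq0$, and $L_+^{(\ell)}>0$ for $\ell\geq2$. Define
\begin{gather*}
m=-Q'/Q,\quad s=m'/m,\quad h=cm,\quad M=m-kc,\\
j=T/2-m',\quad \chi=m^2+m'-h,\quad \kappa=\omega+n-1 .
\end{gather*}
As $r\to\infty$, $m$ converges exponentially to $m_\infty=k+\sqrt\mu$. Note that $m_\infty-1$ has the sign of $\kappa$, and that $\kappa\leq0$ only when $n=1$ and $\mu\leq1/4$. All identities below follow by differentiation from
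\begin{equation}\label{ric}
m'=m^2-nh+T-\omega,\qquad T'=-2mT .
\end{equation}
For example,
\begin{equation}\label{jid}
(Q^2j)'=nQ^2h',\qquad \chi=\omega+(n-1)h-2j .
\end{equation}
Also $\bigl(S^nQ^2(k/S^2-j)\bigr)'=-S^nQ^2\bigl(2k(1-k)c/S^2+kcT\bigr)<0$. Integrating from infinity gives
\begin{equation}\label{jS}
j<k/S^2 .
\end{equation}
Hence $M'>T/2$, and $M$ increases to $\sqrt\mu$. Put $\alpha=k/m_\infty$, $h_0=h(0)$ and $T_0=T(0)$.

\begin{lemma}\label{lem:gs}
\textup{(a)} If $\kappa\geq0$, then
\[
h\geq1,\qquad h'\leq0,\qquad \chi\geq0,\qquad 0\leq3j\leq n(h-1).
\]
Moreover $h/(xQ)$ is nondecreasing, $(3-n)h_0\geq3\omega+2n$, and
\begin{equation}\label{bubble}
T\leq T_0\bigl(1+h_0(x-1)\bigr)^{-2},\qquad S^2T\leq2 .
\end{equation}

\textup{(b)} If $\kappa<0$, then $m'\geq T/2$ and $s\leq1/S$.

\textup{(c)} In all cases, $m'$ and $m_\infty^2-m^2$ are at most $T/(2-\alpha)$.
\end{lemma}

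\begin{proof}
If $\kappa=0$, then $Q=\sqrt2/x$ by uniqueness, and everything is explicit. Let $\kappa\ne0$. We have
\[
(L_+^{(1)}+3-n)(xQ)'=-2\kappa SQ .
\]
The quotient $(xQ)'/(-Q')=x(1/h-1)$ tends to infinity with the sign of $-\kappa$, and it obeys a maximum principle because $L_+^{(1)}Q'=0$. Hence $h-1$ has the sign of $\kappa$ everywhere. In particular $Tx^2$ decreases if $\kappa>0$ and increases if $\kappa<0$. Next,
\begin{equation}\label{bump}
\bigl(S^n\tau^2Q^2h'\bigr)'=2mS^n\tau\sigma Q^2\,(h+1-Tx^2).
\end{equation}
Let $\kappa>0$ and suppose $h'>0$ on a maximal interval. The last factor in \eqref{bump} increases there, so it can only change sign from negative to positive. This is impossible, since $S^n\tau^2Q^2h'$ is positive inside the interval and vanishes at both ends. Thus $h'\leq0$. In the same way $h'\geq0$ if $\kappa<0$. By \eqref{jid}, $j\geq0$ in the first case and $j\leq0$ in the second.

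(a) We have
\[
(S^{n+1}Q^2\chi)'=S^{n+1}Q^2m\bigl((3-n)(h-1)-2\kappa\bigr).
\]
The last factor is nonincreasing. The function $S^{n+1}Q^2\chi$ vanishes at $0$, and it is positive for large $r$ because $\chi\to m_\infty^2-m_\infty$. So $\chi\geq0$. Then
\[
\bigl(Q^2(n(h-1)-3j)\bigr)'=-2ncQ^2\chi\leq0
\]
gives $3j\leq n(h-1)$. Since $\chi(0)=0$, this reads $(3-n)h_0\geq3\omega+2n$ at the origin. Hence $T_0=(n+1)h_0+\omega\leq2(2h_0-1)$.

The function $\partial_x(1/Q)=h/(xQ)$ has logarithmic derivative $\chi/m\geq0$, which gives the first bound in \eqref{bubble}. The second follows from $(2h_0-1)S^2\leq(1+h_0(x-1))^2$.

(b) Here $n=1$. With $C=\cosh(r/2)$,
\[
\bigl(L_+^{(1)}+\tfrac14(2-\vartheta^2)\bigr)(CQ)'=-2\mu C'Q .
\]
The maximum principle now gives $m>\vartheta/2$, so $TC^2$ decreases. The argument used for \eqref{bump}, applied to
\[
\bigl(S\vartheta^2Q^2(m/\vartheta)'\bigr)'=2m\vartheta^2Q^2\,(m/\vartheta-2TC^2),
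\]
shows that $m/\vartheta$ is nonincreasing. That is, $s\leq1/S$, and also $m\geq m_\infty\vartheta$.

(c) For $\kappa\geq0$ we have $m'\leq T/2$. For $\kappa<0$ put $\psi=m'-T/(2-\alpha)$. Then
\[
(Q^{2-2\alpha}\psi)'=2\alpha m_\infty mQ^{2-2\alpha}\bigl(S^{-2}-s(c-m/m_\infty)\bigr).
\]
This is nonnegative, since $0\leq s\leq1/S$ and $c-m/m_\infty\leq c-\vartheta=1/S$. So $\psi\leq0$. In both cases $m^2+T/(2-\alpha)$ decreases to $m_\infty^2$.
\end{proof}

The comparison of $\HS^3$ with $\RR^3$ will need two more monotonicity properties.

\begin{lemma}\label{lem:mono}
Let $n=2$ and $L=c-1/r$. Then $h-j$ is nonincreasing, and $\Theta=2Lm+(Lm)'/m$ is strictly increasing.
\end{lemma}

\begin{proof}
Put $\xi=\chi/m=M+s\geq0$ and $Y=\mu-\xi M$. Then
\[
(h-j)'=-mY,\qquad (S^2Q^2Y)'=-S^2Q^2\bigl(cs^2+(M+\xi)/S^2\bigr).
\]
Clearly $Y>0$ where $M\leq0$. On the half-line $\{M>0\}$, integration from infinity gives $Y>0$. This proves the first claim.

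Next, $\Theta=1-L/r+L(m+\xi)$. The function $L/r$ is strictly decreasing. The function $L/\vartheta=(rx-S)/(r(x-1))$ is increasing, because the ratios $2i/(2i+1)$ of the Taylor coefficients increase. It thus suffices to show that $\vartheta(m+\xi)$ is nondecreasing. Set
\[
Z=S^2(h-1)=1+SxM,\qquad y=Ss,\qquad u=1-xy,
\]
and $E=2u+y-y^2$. Then $0\leq u\leq Z$, since $h'\leq0$ and $\xi\geq0$. We compute
\[
\frac{S^2}{\vartheta}\bigl(\vartheta(m+\xi)\bigr)'=G-4S^2j,\qquad G=\frac{2Z}x+x+1-\frac2x+E .
\]
By \eqref{jS} and Lemma \ref{lem:gs}, it is enough to prove $G\geq\min(4,8Z/3)$.

We first claim that $u\geq\min(Z,1)/(2x)$ for $x\leq3$. We have
\begin{align*}
Sx\,Z'&=2x^2Z-(Z+S^2)u,\\
Sx\,u'&=(1-u)(2-u)+2\mu S^2x^2-2(Z-1)^2 .
\end{align*}
Expanding at $r=0$ gives $\lim u/Z>4/5$. At a point where $u=Z/(2x)$, $Z\leq1$ and $x\leq3$,
\begin{align*}
Sx\Bigl(u-\frac Z{2x}\Bigr)'&>Z\Bigl(4-2Z-\frac{4+x^2}{2x}+\frac{2Z+S^2}{4x^2}\Bigr)\\
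&\geq\frac{Z(x-1)(7x-1-2x^2)}{4x^2}\geq0 .
\end{align*}
So the claim holds while $Z\leq1$. On the half-line $\{Z\geq1\}$ we have $0\leq M<\sqrt\mu$, so $u'>0$ whenever $u<1$. This proves the claim.

For $u\in[0,1]$, the quantity $E$ increases with $u$, and $E\geq2u$. If $u>1$, then $Z>1$ and $Sm>1$. In that case \eqref{jS} gives $-1<y<0$, and so $E\geq2$. At $u=1/(2x)$ with $x\leq3$, we have $y\in[5/18,1/2]$ and hence $y-y^2>1/5$. Altogether $E\geq0$, and for $x\leq3$,
\[
E\geq Z/x\quad\text{if }Z\leq1,\qquad E\geq1/x+1/5\quad\text{if }Z\geq1 .
\]
The resulting lower bounds for $G$ are affine and increasing in $Z$, so we need only check endpoints. At $Z=0$ we have $x+1-2/x\geq0$. For $x\geq3$ and $Z=3/2$ the bound is $x+1+1/x>4$. For $x\leq3$ it is at least $x+1+1/x>8/3$ at $Z=1$, and it is $x+2/x+6/5>4$ at $Z=3/2$.
\end{proof}

\section{Scalar operator estimates at the threshold}\label{sec:scalar}

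For an operator $P$ on radial profiles, write $P\geq_10$ if its quadratic form is nonnegative on the kernel of one linear functional. The functional will always be a point evaluation or the pairing with an eigenfunction.

\begin{lemma}\label{lem:flux}
Let $\rho,W,\Phi>0$ on $(0,R)$. Suppose that $X_*=-\Phi'/(\rho W)$ vanishes at $r_0$ and satisfies $X_*'\geq\Phi/\rho$. Then
\[
\int_0^R\rho WX^2\,dr\leq\int_0^R\rho X'^2\,dr\qquad\text{whenever }X(r_0)=0 .
\]
The inequality is strict if $X_*'>\Phi/\rho$ and $X\neq0$.
\end{lemma}

\begin{proof}
Write $\rho WX^2=-\Phi'X^2/X_*$ and integrate by parts on an interval containing $r_0$. The boundary terms are nonpositive, and $(X^2/X_*)'\leq X'^2/X_*'$.
\end{proof}

A zero $r_0$ exists whenever $\Phi$ vanishes at both ends.

\begin{proposition}\label{prop:comp}
If $n=2$, there is a ground state $\tilde Q$ of $-\Delta\tilde Q+\tilde\mu\tilde Q=\tilde Q^3$ on $\RR^3$ with $Q(r)\leq\tilde Q(r)$ for all $r$.
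\end{proposition}

\begin{proof}
Tildes denote Euclidean quantities, with $\tilde h=\tilde m/r$. For $v=r\tilde Q$,
\[
\bigl(rv^2(\tilde h-\tilde j)\bigr)'=v^2(\tilde T/2-2\tilde\mu).
\]
The right side changes sign once, from positive to negative, so $\tilde h>\tilde j$.

By scaling, $\tilde m\leq C\min(\tilde\mu r,\sqrt{\tilde\mu})$. Since $m\geq\tau$, we have $\tilde m\leq m$ for small $\tilde\mu$. Increase $\tilde\mu$ as far as this inequality persists. Since $\tilde m=\sqrt{\tilde\mu}+1/r+o(1/r)$ at infinity, the last value satisfies $\sqrt{\tilde\mu}<m_\infty$. Hence
\[
y=\frac{m-\tilde m}{r\Pi}\geq0,\qquad \Pi=Q\tilde Q,
\]
vanishes at some $r_1\in[0,\infty)$.

Write \eqref{ric} as $m'=m^2-2m/r+T-\omega-2Lm$ and subtract the Euclidean equation. With $\Sigma=m+\tilde m$ we get
\begin{equation}\label{first}
ry'+(3-2r\Sigma)y=\Pi^{-1}(T-\tilde T+\tilde\mu-\omega-2Lm).
\end{equation}
Differentiating once more gives
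\begin{equation}\label{second}
y''+\Bigl(\frac4r-2\Sigma\Bigr)y'=Py+\frac{2m}{r\Pi}(\tilde\mu-\omega-\Theta),
\end{equation}
where $P=2(h-j)+2(\tilde h-\tilde j)-(\tilde\mu-\omega)$.

Suppose $r_1>0$. At $r_1$ we have $y=y'=0$ and $y''\geq0$, so $\tilde\mu-\omega\geq\Theta(r_1)$. Also $m'=\tilde m'$ there, and \eqref{first} becomes
\[
2(h-j)(r_1)-(\tilde\mu-\omega)=2(\tilde h-\tilde j)(r_1)>0 .
\]
By Lemma \ref{lem:mono}, both $P$ and $\tilde\mu-\omega-\Theta$ are positive on $(0,r_1)$. Then $r^4\Pi^2y'$ is strictly increasing on $[0,r_1]$, although it vanishes at both ends. This is a contradiction.

So $r_1=0$. This means $h_0=\tilde h_0$, and \eqref{second} gives $\tilde\mu-\omega\geq\Theta(0)>0$. Therefore $T_0=3h_0+\omega<3\tilde h_0+\tilde\mu=\tilde T_0$. Since $m\geq\tilde m$, the result follows.
\end{proof}

\begin{proposition}\label{prop:scalar}
The operator $L_+$ has no radial kernel, and the following hold.
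\begin{enumerate}
\item[(a)] $A_1\geq\frac{2+\alpha}{2-\alpha}T$.
\item[(b)] If $\kappa<0$, then $A_2\geq\frac{4+\alpha}{2-\alpha}T\geq3T$. If $\kappa\geq0$, then $A_2\geq\frac52T$ and $A_2+\mu\geq\frac92T$.
\item[(c)] If $n=2$ or $\kappa<0$, then $A_0-3T\geq_10$.
\item[(d)] If $n=1$ and $\kappa\geq0$, then $A_0-\frac73T-\frac34\sigma\geq_10$ and $A_0+2\mu-5T\geq_10$.
\item[(e)] $A_1-3T\geq_10$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a), (b) For $u=m^\ell Q^\alpha$,
\begin{align*}
\frac{A_\ell u}u&=2\ell\bigl(T-(1-\alpha)m'\bigr)+\alpha\bigl(T-(1-\alpha)(m_\infty^2-m^2)\bigr)\\
&\qquad+\ell(\ell-1)(S^{-2}-s^2).
\end{align*}
By Lemma \ref{lem:gs}(c), the first two terms add up to at least $\frac{2\ell+\alpha}{2-\alpha}T$. A positive supersolution gives the corresponding form inequality. This proves (a). It also proves (b) for $\kappa<0$, where $\alpha>1/2$ and $0\leq s\leq1/S$. For $\kappa\geq0$, use $A_2\geq A_1+3/S^2\geq A_1+\frac32T$, together with (a) and $L_+^{(1)}\geq0$.

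(c) If $n=2$, multiplication by $S$ turns $A_0$ into $-\partial_r^2$, as multiplication by $r$ does on $\RR^3$. By \cite{CHS}, the radial operator $-\Delta+1-3\tilde Q^2$ on $\RR^3$, for $\tilde\mu=1$, has no eigenvalue in $[0,1]$. It has exactly one negative eigenvalue. By scaling, $-\partial_r^2-3\tilde T\geq_10$ for every $\tilde\mu$, and Proposition \ref{prop:comp} gives (c).

If $\kappa<0$, write the profile as $Q^\alpha X$. We have $A_0Q^\alpha\geq0$ by the computation above. Apply Lemma \ref{lem:flux} with $\rho=SQ^{2\alpha}$, $W=3T$ and $\Phi=\rho mT$. Then $3X_*=(1+2\alpha)m^2+\omega-T$, and $m'\geq T/2$ gives $X_*'\geq mT$.

(d) \emph{First inequality.} Write the profile as $x^{-1/2}X$, and note that $A_0x^{-1/2}=\frac34\sigma x^{-1/2}$. We apply Lemma \ref{lem:flux} with
\[
\rho=\tau,\quad W=\tfrac73T,\quad \Phi=\tau^2TF,\quad F=2h-j+\tfrac34\Lambda,\quad\Lambda=\omega+1 .
\]
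One finds
\[
N:=\frac{\Phi'}{\tau T}=2T-3\omega-m^2-\tau^2(3h-2j)+\tfrac32\Lambda(\sigma-\tau^2h).
\]
We must show that $H=x^2(-N'/\tau-\frac73TF)$ is nonnegative. With $\hat T=x^2T$ and $\hat\jmath=x^2j$,
\begin{align*}
H&=\hat T\bigl(\tfrac13h+\tfrac73j+\tfrac12-\Lambda\bigr)+4(h-j)-4hS^2j\\
&\qquad+h-\hat\jmath+3\Lambda+\tfrac32\Lambda(h-\hat\jmath)-2h\hat\jmath .
\end{align*}
We have $\hat\jmath=j+S^2j$ and $S^2j\leq\frac12$. Also $j\leq\min(\omega/2,(h-1)/3)$, by \eqref{jid} and Lemma \ref{lem:gs}. So $\hat\jmath\leq\min(\Lambda/2,h/3+1/6)$. Since $h'\leq0$, we have $\hat T\leq2(h+\hat\jmath)$. These bounds give
\begin{gather*}
H\geq E(\hat T,\hat\jmath)+\tfrac13h+\tfrac{11}6\Lambda,\\
E(p,e):=p\bigl(\tfrac13h+\tfrac73e-\Lambda\bigr)+\tfrac32\Lambda(h-e)-2he .
\end{gather*}
Replacing $\hat\jmath$ by $e=\min(\hat\jmath,h/3)$ increases $E$ by at most $\Lambda/4+h/3$. Hence $H\geq E(\hat T,e)$.

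Since $h/(xQ)$ is nondecreasing and $h_0\geq1+3\omega/2$,
\[
0\leq\hat T\leq h^2(2h_0+\omega)/h_0^2\leq2h^2/\Lambda .
\]
Now $E$ is affine in each variable. We have $E(0,e)\geq0$, because $e\leq\min(h/3,\Lambda/2)$. With $p=2h^2/\Lambda$ and $y=h/\Lambda$,
\[
E(p,0)=\tfrac23\Lambda h\bigl(y-\tfrac32\bigr)^2,\qquad
E(p,\tfrac h3)=\Lambda h\bigl(\tfrac{20}9y^2-\tfrac83y+1\bigr).
\]
Both are nonnegative, so $H\geq0$.

\emph{Second inequality.} The operator is $L_--W$ with $W=4T-\mu$. Write the profile as $QX$. Apply Lemma \ref{lem:flux} on the interval $\{W>0\}$, with $\rho=SQ^2$ and $\Phi=\rho mT$. Then $X_*=TN/W$, where now $N=3m^2+\omega-T$, and
\[
X_*'-mT=mTW^{-2}\bigl(W(6m'+2T-W)+2\mu N\bigr).
\]
From $m'\leq h$ and $3j\leq h-1$ we get $h-j\geq T/4+1/2$. So
\[
N=3(h-j)+4\omega-\tfrac52T\geq4\mu+\tfrac12-\tfrac74T .
\]
Thus $X_*$ is negative at $0$ and positive near the other end. Using also $6m'\geq3T-3\omega$, the bracket above is at least
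\[
4T^2-\bigl(\tfrac{25}2\mu-3\bigr)T+10\mu^2 .
\]
This has negative discriminant, since $\mu\geq1/4$.

(e) Given (c) and (d), it remains to show $\frac23S^2T\leq1+\frac34\tau^2$ when $n=1$ and $\kappa\geq0$. For $x\geq2$ this follows from $S^2T\leq2$. For $y=x-1\leq1$, use $T_0\leq\frac83h_0$ and $(1+h_0y)^2\geq4h_0y$ in \eqref{bubble}. This gives $\frac23S^2T\leq\frac49(y+2)$, while $\tau^2\geq\frac34y$.

Finally we consider the radial kernel. It suffices to show that $L_+^{(0)}$ is positive definite on a subspace of codimension one. In case (c) this is clear. In case (d), apply Lemma \ref{lem:flux} with $\rho=SQ^2$, $W=2T$ and $\Phi=\rho T\vartheta$. Then $X_*=2m\vartheta-\frac12$, and the strict condition is $j<h/x$. For $x\leq3$ it follows from $3j\leq h-1$, and for $x\geq3$ from \eqref{jS}.
\end{proof}

\section{Absence of internal modes, resonances and embedded eigenvalues}\label{sec:spec}

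\begin{proof}[Proof of Theorem \ref{thm:spec}(i)]
The description of the kernel follows from Proposition \ref{prop:scalar}. The implicit function theorem gives the branch, with $L_+\partial_\mu Q=-Q$. Let $\varphi_1=L_-(r^2Q/2)$, which is orthogonal to $Q$. A commutator computation gives $L_+\varphi_1=fQ$, where
\[
f=4\mu+n(2-n)\frac{rc-1}{S^2}+2T(nrc-1).
\]
With $\rho=S^nQ^2$ we have $S^nQ\varphi_1=-(r\rho)'$. So $\ip{L_+\varphi_1,\varphi_1}$ is a positive multiple of $\int r\rho f'\,dr$.

The function $(rc-1)/S^2$ is decreasing, since $3\sinh2r<2r(2+\cosh2r)$. For the last term of $f$, integration by parts gives
\[
2\int r\rho\bigl(T(nrc-1)\bigr)'dr=\int\rho T\Bigl(n\bigl(rc-\tfrac{r^2}{S^2}\bigr)+1-n^2r^2c^2\Bigr)dr .
\]
This is negative, because $rc-r^2/S^2<\frac23r^2<r^2c^2-1$. Hence $\ip{L_+\varphi_1,\varphi_1}<0$.

Now $\partial_\mu Q$ is $L_+$-orthogonal to $\varphi_1$, and on radial functions $L_+$ is invertible with one negative eigenvalue. Therefore $-\ip{Q,\partial_\mu Q}=\ip{L_+\partial_\mu Q,\partial_\mu Q}>0$. As usual (see \cite{CGNT}), minimizing $\ip{L_+\varphi,\varphi}/\ip{L_-^{-1}\varphi,\varphi}$ over $Q^\perp$ gives $\nu>0$ and radial, exponentially decaying functions with
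\begin{equation}\label{unst}
L_+\varphi_0=-\nu\psi_0,\qquad L_-\psi_0=\nu\varphi_0,\qquad 2\ip{\varphi_0,\psi_0}=1 .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}(ii)]
Project a solution of \eqref{LS} onto one spherical harmonic, and suppose the result is nonzero. With $\varphi=a+b$ and $\psi=a-b$,
\[
L_+\varphi=\lambda\psi,\qquad L_-\psi=\lambda\varphi .
\]
The function $S^kb$ decays exponentially. So does $S^ka$ if $\lambda<\mu$. For $\lambda\geq\mu$ we have $S^ka=a_\infty e^{\pm i\sqrt{\lambda-\mu}\,r}$ up to an exponentially small error. The same statements hold after differentiation.

\emph{The case $\lambda\leq\mu$.} We may take $\varphi$ and $\psi$ real. Consider the form
\begin{align*}
\cJ&=\ip{(A-3T)\varphi,\varphi}+\ip{(A-T)\psi,\psi}+\mu\norm{\varphi-\psi}_2^2\\
&=2\ip{(A-2T)a,a}+2\ip{(A+2\mu-2T)b,b}-4\ip{Ta,b}.
\end{align*}
A threshold solution is approximated by its cutoffs at radius $R$ with error $O(1/R)$ in the form of $A$. So Proposition \ref{prop:scalar} applies to it as well.

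We claim that $\cJ$ is positive definite on a subspace of codimension $2$ if $\ell=0$, codimension $1$ if $\ell=1$, and codimension $0$ if $\ell\geq2$. The first expression for $\cJ$ shows this for $\ell=1$, for $\ell=0$ in case (c), and for $\ell\geq2$ when $\kappa<0$. In the remaining cases the second expression gives
\[
\cJ\geq\int\tfrac32\sigma a^2+\tfrac23T(a-3b)^2\quad(\ell=0),\qquad
\cJ\geq\int T(a^2-4ab+5b^2)\quad(\ell\geq2).
\]
This proves the claim.

Let $e=(\varphi,\psi)$ be our solution. For any pair $e_1=(\varphi_1,\psi_1)$,
\[
\cJ(e,e_1)=(\lambda-\mu)\bigl(\ip{\psi,\varphi_1}+\ip{\varphi,\psi_1}\bigr).
\]
Since $\lambda\ip{\varphi,\psi}=\ip{L_-\psi,\psi}\geq0$ when $\lambda<\mu$, we have $\cJ(e,e)\leq0$. This rules out $\ell\geq2$.

For $\ell=1$, the pair $(Q'/\mu,(L_-^{(1)})^{-1}Q')$ is negative for $\cJ$. For $\ell=0$, the pairs $(\varphi_0,0)$ and $(\partial_\mu Q,-Q/\mu)$ are negative and $\cJ$-orthogonal. All three pairs are $\cJ$-orthogonal to $e$, by the eigenvalue equations and $\lambda\ne0$. So $\cJ\leq0$ on a space of dimension $2$ if $\ell=1$, and of dimension $3$ if $\ell=0$. This contradicts the claim.

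\emph{The case $\lambda>\mu$.} The Wronskian $S^n\im(\bar aa'+\bar bb')$ is constant and vanishes at $0$, so $a_\infty=0$. By Levinson's theorem we may normalize the solution to be real, with $S^kb\sim e^{-\sqrt{\mu+\lambda}\,r}$ and $a=o(b)$. Then $\varphi$ and $\phi=-\psi$ are positive for large $r$, and
\[
L_+\varphi=-\lambda\phi,\qquad L_-\phi=-\lambda\varphi .
\]
Let $\ell\geq1$, and let $r_0$ be the last zero of $\varphi\phi$, or $0$ if there is none. One of $\varphi$, $\phi$, restricted to $(r_0,\infty)$, is then a negative direction for $L_+^{(\ell)}$ or $L_-^{(\ell)}$. This is impossible.

Let $\ell=0$. Put $X=\varphi/Q$, $Y=\phi/Q$, $\rho=S^nQ^2$, and
\[
\Phi=\int_r^\infty\rho X,\qquad \Psi=\int_r^\infty\rho TX .
\]
The equations become
\[
\rho Y'=-\lambda\Phi,\qquad \rho X'=2\Psi-\lambda\int_r^\infty\rho Y .
\]
In particular $\Phi(0)=0$. Let $(r_0,\infty)$ be the largest half-line on which $\Psi>0$. On its closure,
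\[
\Phi=\frac\Psi T+\int_r^\infty\Bigl(\frac1T\Bigr)'\Psi>0 .
\]
Hence $r_0>0$ and $\Psi(r_0)=0$. On $(r_0,\infty)$ we get $Y>0$, and so $\rho X'<2\Psi$. With $I=\int_{r_0}^\infty\Psi^2/\rho$, it follows that
\[
\int_{r_0}^\infty\rho TX^2=\int_{r_0}^\infty\Psi X'<2I .
\]
Define $w$ by $w'=\mathbf 1_{r>r_0}\Psi/\rho$ and $\int_0^\infty\rho Tw=0$. Since $L_+Q=-2TQ$, the operator $L_+$ is nonnegative on $(TQ)^\perp$. Thus $2\int\rho Tw^2\leq\int\rho w'^2=I$. The Cauchy--Schwarz inequality now gives $I=\int_{r_0}^\infty\rho TXw<I$, a contradiction.
\end{proof}

\section{Estimates along a moving soliton}\label{sec:mod}

Let $X_1,\dots,X_{n+1}$ generate the translations along orthogonal geodesics through the origin, and put $Y_a=-L_-^{-1}X_aQ$. In polar coordinates the $X_a$ have bounded coefficients for $r\geq1$. So $Q$, $\partial_\mu Q$, $Y_a$ and their derivatives along the $X_b$ are $O(e^{-(k+3\sqrt\mu/4)r})$.

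The generalized kernel of $\cL$ is spanned by $iQ$, $\partial_\mu Q$, $X_aQ$ and $iY_a$. The pairings $\ip{Q,\partial_\mu Q}$ and $\ip{X_aQ,Y_a}$ are nonzero. By the implicit function theorem, a $\delta$-trapped solution can be written as
\begin{equation}\label{dec}
u=e^{i\theta}\pi_g(Q+ip\cdot Y+\eta),\qquad |\hat\mu-\mu|+|p|+\norm\eta_{H^1}\lesssim\delta,
\end{equation}
with
\begin{equation}\label{orth}
\re\eta\perp Q,\ Y_a,\qquad \im\eta\perp\partial_\mu Q,\ X_aQ .
\end{equation}
In these formulas and in \eqref{etaeq}, the profiles are taken at the frequency $\hat\mu(t)$. The parameters are $C^1$ in time, and they are continuous under weak limits of $u$ with bounded centers. We choose the frame $g(t)$ to be parallel along $\gamma(t)=g(t)\cdot0$. Then $\partial_t\pi_g=-\pi_g\,v\cdot X$, where $v$ is the velocity of $\gamma$ in this frame.

For a function $f$ write $f^\sharp=e^{i\theta}\pi_gf$. Then $(i\partial_t+\Delta)\eta^\sharp=-f^\sharp$, where
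\begin{equation}\label{etaeq}
\begin{aligned}
f&=V\eta+\mathcal N(ip\cdot Y+\eta)+\bigl(i\dot{\hat\mu}\,\partial_\mu-(\dot\theta-\hat\mu+k^2)\bigr)(Q+ip\cdot Y)\\
&\qquad-\dot p\cdot Y+i(p-v)\cdot XQ+(v\cdot X)(p\cdot Y),
\end{aligned}
\end{equation}
with $V\eta=T(2\eta+\bar\eta)$ and $\mathcal N(z)=Q(z^2+2|z|^2)+|z|^2z$.

Let $\beta>0$ be small, and set $N(t)=\norm{e^{-\beta r}\eta(t)}_\cY$. When we differentiate \eqref{orth}, the terms linear in $\eta$ alone cancel, and we obtain
\begin{equation}\label{modeq}
\begin{gathered}
|\dot{\hat\mu}|+|\dot\theta-\hat\mu+k^2|+|v-p|\lesssim|p|^2+N^2,\\
|\dot p|\lesssim|p|^3+|p|N+N^2 .
\end{gathered}
\end{equation}
No term of size $|p|^2$ occurs in $\dot p$. Indeed, such terms are even under the point reflection, while $X_aQ$ is odd.

For a non-radiating solution we have
\begin{equation}\label{duh}
u(t)=i\int_{-\infty}^te^{i(t-s)\Delta}|u|^2u\,ds=-i\int_t^\infty e^{i(t-s)\Delta}|u|^2u\,ds .
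\end{equation}
The integrals converge absolutely in $\cY$ and weakly in $H^1$. Conversely, \eqref{duh} implies that $u$ is non-radiating. Since $u-\eta^\sharp$ is bounded in $\cY'$, the same formulas hold for $\eta^\sharp$ with source $f^\sharp$.

Let $\Gamma(t)=\min(|t|^{-7/8},|t|^{-5/4})$, so that $\Gamma*\Gamma\lesssim\Gamma$.

\begin{proposition}\label{prop:lin}
Let $\beta$ and $\delta$ be small, and let $\varphi$ be bounded above with Lipschitz constant at most $\beta$. If $u$ is non-radiating and $\delta$-trapped on $\RR$, then
\[
\norm{e^\varphi\eta^\sharp(t)}_\cY\lesssim\int\Gamma(t-s)\,e^{\varphi(\gamma(s))}|p(s)|^2\,ds .
\]
If instead $u$ is $\delta$-trapped on $[0,\infty)$, the same holds with $b+\Gamma*b$ added on the right, where $b(t)=\mathbf 1_{t\geq0}\norm{e^\varphi e^{it\Delta}\eta^\sharp(0)}_\cY$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the projection onto the generalized kernel of $\cL$ given by \eqref{orth} at frequency $\mu$. Put
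\[
V_*=V+i\Pi,\qquad K(t)=i\mathbf 1_{t>0}\,e^{-it(A+\mu)}V_* .
\]
This is the Duhamel kernel for $\cL-\Pi$. We complexify these real-linear operators. By Lemma \ref{lem:disp} and the kernel formulas, $K(t)$ is compact on $\cY$, norm continuous for $t>0$, and $O(D(t))$.

We claim that $I-\hat K(\lambda)$ is invertible for real $\lambda$. An element $\eta$ of its kernel satisfies $(i\lambda-\cL+\Pi)\eta=0$. Applying $\Pi$ shows that $\Pi\eta=0$. If $\lambda\neq0$, then $\eta$ gives a solution of \eqref{LS}, so it vanishes. If $\lambda=0$, then $\eta\in\ker\cL$, so $\eta=\Pi\eta=0$. The Fredholm alternative proves the claim.

We now use the Wiener lemma for operator-valued kernels in $L^1(\ip t^{1/4}dt)$ \cite{BP,BK}. It states that invertibility of $I-\hat K(\lambda)$ for all real $\lambda$ implies $(I-K*)^{-1}=I+J*$, with $J$ in the same class. We check that $\norm{J(t)}\lesssim\Gamma(t)$. For $|t|\leq1$ this follows from
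\[
J=K+\dots+K^{*6}+K^{*3}*J*K^{*3},
\]
since $D^{*3}\in L^2$. For $|t|\geq1$, apply the resolvent identity to $e^{i\eps t}K$ and $K$, divide by $\eps$, and let $\eps\to0$. This gives $tJ=(I+J)*(tK)*(I+J)$, which is $O(\ip t^{-1/4})$.

Set $\varphi_t=\varphi\circ g(t)$ and $\zeta=e^{\varphi_t}\eta$. In the second case of the proposition, extend $\zeta$ by zero to $t<0$. Below, $o(1)$ tends to zero with $\beta$ and $\delta$. By \eqref{orth}, $\Pi\eta=O(\delta N)$. Together with \eqref{etaeq} and \eqref{modeq}, this gives
\[
\norm{e^{\varphi_t}f-V_*\zeta}_{\cY'}\lesssim e^{\varphi(\gamma)}|p|^2+o(1)\norm\zeta_\cY .
\]
In Duhamel's formula for $\zeta$, the source $e^{\varphi_s}f(s)$ is propagated by
\[
E(t,s)=ie^{-i(\theta(t)-\theta(s))}\,e^{\varphi_t}\,\pi_{g(t)^{-1}g(s)}\,e^{i(t-s)\Delta}\,e^{-\varphi_s},
\]
which has norm $O(D(t-s))$. We claim that
\[
\norm{E(t,s)V_*-K(t-s)}\leq o(1)\,\Gamma(t-s).
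\]
For $t-s\notin[\eps,1/\eps]$ this holds because $D/\Gamma$ is small. For $t-s\in[\eps,1/\eps]$, approximate $V_*$ in norm by an operator whose range is supported in a fixed compact set. The isometry $g(t)^{-1}g(s)$ is $o(1)$ from the identity, and $\dot\theta=\omega+o(1)$. So the integral kernels converge locally uniformly. They are dominated by $e^{-(k-2\beta)r}\in\cY$, and the claim follows.

Inverting $I-K*$, we obtain
\[
\norm\zeta_\cY\lesssim b+\Gamma*\bigl(b+e^{\varphi(\gamma)}|p|^2\bigr)+o(1)\,\Gamma*\norm\zeta_\cY .
\]
Since $\norm\zeta_\cY$ is bounded, the last term is removed by iteration.
\end{proof}

From now on $\beta$ is fixed, and constants do not depend on $\delta$.

\section{Absence of traveling waves}\label{sec:liou}

We begin with a property of nearly geodesic curves. Let $\ell(t)=\int_0^t|p|$. For a point $y$, let $G$ be the derivative of $\log\cosh d(\cdot,y)$ at $\gamma(t)$ in the direction $p/|p|$.

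\begin{lemma}\label{lem:geo}
Suppose that on some interval $p\neq0$, $|v-p|\leq\eps|p|$ and $|\dot p|\leq\eps|p|^2$, with $\eps$ small. If $G(t_0)\geq-\frac12$ and $t\geq t_0$, or if $G(t_0)\leq\frac12$ and $t\leq t_0$, then
\[
d(\gamma(t),y)\geq d(\gamma(t_0),y)+\tfrac12|\ell(t)-\ell(t_0)|-C .
\]
In particular $\int e^{-\beta d(\gamma,y)}|p|\,dt\lesssim1$ over the interval, uniformly in $y$.
\end{lemma}

\begin{proof}
The Hessian of $F=\cosh d(\cdot,y)$ is $F$ times the metric. With $H=FG$ we get
\[
dF/d\ell=H+O(\eps F),\qquad dH/d\ell=F+O(\eps F).
\]
So $dG/d\ell=1-G^2+O(\eps)$, and the condition $G\geq-\frac12$ persists forward in time. While it holds, $d\log(F+H)/d\ell\geq\frac12$. The backward case is symmetric. For the last statement, take $t_0$ to be a zero of $G$ or an endpoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liou}]
Proposition \ref{prop:lin}, with $\varphi=0$ and with $\varphi=-\beta d(\cdot,\gamma(t))$, gives
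\begin{equation}\label{Nest}
\norm\eta_\cY\lesssim\bar p^{\,2},\qquad
N(t)\lesssim\int\Gamma(t-s)\,e^{-\beta d(\gamma(t),\gamma(s))}|p(s)|^2\,ds,
\end{equation}
where $\bar p=\sup|p|$. If $\bar p=0$, then $\eta=0$, and \eqref{modeq} finishes the proof. We assume $\bar p>0$ and derive a contradiction.

\smallskip
\emph{Step 1: regularity.} Take a difference quotient in time of the first formula in \eqref{duh}. For $t-s>\eps$, move it onto the propagator and use Lemma \ref{lem:disp}. For $t-s<\eps$, the contribution is $O(\eps^{1/4})$ times the $L^\infty_tL^4$ norm of the quotient, and this is absorbed. So $\partial_tu$ is bounded in $L^4$. Elliptic regularity on unit balls then bounds $u$ in $L^\infty$, and hence in $C^{1,1/4}$, uniformly in time. The same bounds hold for $\eta$.

\smallskip
\emph{Step 2: the path is nearly geodesic.} We claim that $N\leq|p|^{3/2}$ at all times. If not, let $p_*>0$ be the supremum of $N^{2/3}$ over the times at which this fails. Then $N\leq\max(|p|,p_*)^{3/2}$ at all times, so
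\[
|\dot p|\lesssim\max(|p|,p_*)^{5/2}.
\]
Thus $|p|$ needs time at least $L=c\,p_*^{-3/2}$ to cross either of the ranges $[p_*,2p_*]$ and $[2p_*,4p_*]$.

Choose $t_1$ with $|p(t_1)|\leq p_*$ and $N(t_1)\geq\frac12p_*^{3/2}$. Divide $\RR$ into the windows $t_1+[iL,(i+1)L]$. The windows on which $|p|\leq4p_*$ contribute $O(p_*^2)$ to \eqref{Nest} at time $t_1$. Every other window is at distance at least $L$ from $t_1$, and $|p|\geq2p_*$ throughout it. Lemma \ref{lem:geo} applies there, so the window contributes $O((|i|L)^{-5/4})$. Summing gives
\[
p_*^{3/2}\lesssim p_*^2+p_*^{15/8}.
\]
This is false for small $\delta$, which proves the claim.

Consequently $|\dot p|\lesssim|p|^{5/2}$. So $p$ never vanishes, and Lemma \ref{lem:geo} applies on all of $\RR$.

\smallskip
\emph{Step 3: localization.} By \eqref{Nest}, $f=|\eta|^2\eta+f_1$ with $\norm{e^{\beta r}f_1}_{\cY'}\lesssim\bar p^{\,2}$. The weights
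\[
\varphi_t=\min\bigl(R,\ \beta\,d(\cdot,\gamma((-\infty,t]))\bigr)
\]
are nonincreasing in $t$. So Duhamel's formula from $-\infty$ and Lemma \ref{lem:disp} give $\norm{e^{\varphi_t}\eta^\sharp(t)}_\cY\lesssim\bar p^{\,2}$, after absorbing the cubic term. Let $R\to\infty$. Duhamel's formula from $+\infty$ gives the same bound with the future half $\gamma([t,\infty))$ of the path.

By Lemma \ref{lem:geo}, each point $y$ is at distance at least $d(y,\gamma(t))-C$ from one of the two halves. Therefore
\begin{equation}\label{loc}
\norm{e^{\beta r}\eta}_\cY+\norm{e^{\beta r}f}_{\cY'}\lesssim\bar p^{\,2}.
\end{equation}
Interpolating with Step 1, we find $a\in(0,\frac12)$, independent of $\delta$, such that
\begin{equation}\label{point}
|u(t,y)|+|\nabla u(t,y)|\lesssim e^{-a\,d(y,\gamma(t))}.
\end{equation}

\smallskip
\emph{Step 4: the speed is bounded below.} Let $|p(t_0)|\geq\bar p/3$. By Step 2, for $s<t_0<s'$,
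\[
\ell(s')-\ell(s)\gtrsim\min\bigl(\bar p\,(s'-s),\ (s'-s)^{1/3}\bigr).
\]
Pair the two Duhamel formulas for $\eta^\sharp(t_0)$ in the inner product $\ip{(1+A)\cdot,\cdot}$.

Since $\eta$ is bounded, $\norm f_{H^1}\lesssim\norm\eta_{H^1}+\bar p^{\,2}$. By Gronwall's inequality, the region $|s-t_0|,|s'-t_0|\leq\eps$ contributes $O(\eps^2)(\norm{\eta(t_0)}_{H^1}^2+\bar p^{\,4})$. By \eqref{loc} and Lemmas \ref{lem:disp} and \ref{lem:geo}, the rest contributes at most
\[
C_\eps\,\bar p^{\,4}\int_0^\infty t^{-1/2}e^{-c\min(\bar pt,\,t^{1/3})}\,dt\lesssim_\eps\bar p^{\,7/2}.
\]
Hence $\norm{\eta(t_0)}_{H^1}^2\lesssim\bar p^{\,7/2}$.

The action $\cS_\lambda(u)=\frac12\ip{(A+\lambda)u,u}-\frac14\norm u_4^4$ is conserved for each $\lambda$. Choose $\mu_*$ with $\norm{Q_{\mu_*}}_2=\norm u_2$. By \eqref{orth} and Theorem \ref{thm:spec}(i), $\hat\mu-\mu_*=O(|p|^2+\norm\eta_2^2)$. Expanding the action gives
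\[
\cS_{\mu_*}(u)-\cS_{\mu_*}(Q_{\mu_*})=\bigl(\tfrac12\ip{L_-Y_1,Y_1}+O(\delta)\bigr)|p|^2+O(\norm\eta_{H^1}^2).
\]
The left side is constant in time. It cannot agree with the right side both at a time when $|p|\geq0.9\,\bar p$ and at a time when $|p|=\bar p/3$. So $|p|>\bar p/3$ at all times.

\smallskip
\emph{Step 5: a moving wave would decay too fast.} Choose horospherical coordinates in which $\gamma(0)$ is the point $\rho=0$, $z=0$, and $p(0)$ is orthogonal to $\partial_\rho$. On $\Omega=\{|z|<\frac1{10},\ \rho>3\}$ we have $|G(0)|\leq\frac12$. By Lemma \ref{lem:geo}, Step 4 and \eqref{point},
\[
|u|+|\nabla u|\lesssim e^{-a(\rho+\bar p|t|/6)}\quad\text{on }\Omega .
\]
Take cutoffs $\chi_0,\chi_1,\dots$ supported in $\Omega$, each a product of a function of $z$ and a function of $\rho$. We require that $\chi_i=1$ on the support of $\chi_{i+1}$ and on $\Omega'=\{|z|<\frac1{20},\ \rho>4\}$. Then $F_i=(i\partial_t+\Delta)(\chi_iu)$ satisfies
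\begin{equation}\label{Fi}
|F_i|\lesssim(e^{-\rho}+|u|^2)(|u|+|\nabla u|)\,\mathbf 1_{\operatorname{supp}\chi_i}.
\end{equation}
Now $e^{-\rho/2}\in L^6(\Omega)$, and $u$ is bounded in $H^1$. So H\"older's inequality gives $\norm{e^{a\rho}F_i(t)}_2\lesssim e^{-c\bar p|t|}$.

For $\psi\in C_c^\infty$ we have $\norm{[\Delta,\chi_i]e^{it\Delta}\psi}_2\lesssim_\psi\ip t^{-3/2}$, since $e^{-\rho}\in L^4(\Omega)$. So $e^{-it\Delta}\chi_ie^{it\Delta}\psi$ converges in $L^2$ as $t\to\pm\infty$. As $u$ is non-radiating, it follows that $e^{-it\Delta}\chi_iu\wto0$. Thus Lemma \ref{lem:pw} applies to each $\chi_iu$.

We start from $\norm{e^{a\rho}F_0}_{L^2_{t,y}}\lesssim\bar p^{\,-1/2}$. By Lemma \ref{lem:pw} and \eqref{Fi}, a bound for $e^{\sigma\rho}F_i$ gives the same bound for $e^{(\sigma+a/2)\rho}F_{i+1}$. The constants in the lemma do not depend on $\bar p$. So after finitely many steps,
\[
\int_\RR\norm{e^{(\sqrt\mu+1)\rho}u(t)}_{L^2(\Omega')}^2\,dt\leq C/\bar p ,
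\]
with $C$ independent of $\delta$. At some time $|t|\leq1/\bar p$, the integrand is therefore at most $C$.

At that time $d(\gamma(t),\gamma(0))\leq2$, and $u(t)$ is within $O(\delta)$ of a ground state centered at $\gamma(t)$. The $L^2$ norm of this ground state on $\Omega'\cap\{R<\rho<R+1\}$ is at least $ce^{-\sqrt\mu R}$. Hence
\[
ce^{-\sqrt\mu R}\leq C\delta+Ce^{-(\sqrt\mu+1)R}.
\]
Taking $R$ large and then $\delta$ small gives a contradiction.
\end{proof}

\section{Asymptotic stability}\label{sec:as}

\begin{proof}[Proof of Theorem \ref{thm:as}]
Write $F(u)=|u|^2u$. By Lemma \ref{lem:disp}, $e^{-it\Delta}u(t)$ has a weak limit $u_+$ in $H^1$. The function $w(t)=u(t)-e^{it\Delta}u_+$ satisfies
\begin{equation}\label{wduh}
\begin{aligned}
w(t)&=-i\int_t^\infty e^{i(t-s)\Delta}F(u)\,ds\\
&=e^{it\Delta}(u(0)-u_+)+i\int_0^te^{i(t-s)\Delta}F(u)\,ds .
\end{aligned}
\end{equation}
Free waves with data in $H^1$ tend to zero in $\cY$.

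Given $t_j\to\infty$, set $u_j(t)=e^{-i\theta(t_j)}\pi_{g(t_j)}^{-1}u(t_j+t)$. Along a subsequence, $u_j(t)\wto W(t)$ in $H^1$ for every $t$. The limit is a solution, and it is $C\delta$-trapped on $\RR$ because the parameters have bounded derivatives. By dominated convergence in \eqref{wduh}, it satisfies \eqref{duh}. Theorem \ref{thm:liou} gives
\[
W(t)=e^{i(\mu_+-k^2)t}Q_{\mu_+},
\]
where $\mu_+$ may at first depend on the sequence. It follows that $p\to0$ and $N\to0$. By \eqref{modeq}, $v\to0$ and $\dot\theta-\hat\mu+k^2\to0$.

Let $m$ be the supremum of $\limsup_j\norm{u_j(0)-W(0)}_4$ over all such sequences. Then $m\lesssim\delta$. Shifting the sequence shows that $m$ bounds the corresponding quantity at every time $s$. By local compactness,
\[
\limsup_j\norm{F(u_j(s))-F(W(s))}_{4/3}\leq m^3 .
\]
Duhamel's formula then gives $m\lesssim m^3$, so $m=0$. Hence $F(u_j(s))\to F(W(s))$ in $L^{4/3}$ for each $s$.

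Now pair the two formulas in \eqref{wduh} at time $t_j$ in the inner product of $\cE$. The free term tends to zero, because $e^{-it\Delta}w(t)\wto0$. By \eqref{short}, the region where both time variables are within $\eps$ of $t_j$ contributes $O(\eps^{2c})$. The rest is a double integral over $s<t_j<s'$, dominated by $C_\eps(s'-s)^{-5/2}$, which is integrable there. It therefore converges to the corresponding integral for $W$.

Since $W$ satisfies \eqref{duh}, letting $\eps\to0$ gives $\norm{w(t_j)}_\cE\to\norm{Q_{\mu_+}}_\cE$. Together with weak convergence, this gives
\[
\norm{w(t_j)-e^{i\theta(t_j)}\pi_{g(t_j)}Q_{\mu_+}}_\cE\to0 .
\]
Conservation of energy now yields
\[
\cS_0(u)=\tfrac12\norm{u_+}_\cE^2+\cS_0(Q_{\mu_+}).
\]
Since $\partial_\mu\cS_0(Q_\mu)=-\frac\mu2\partial_\mu\norm{Q_\mu}_2^2>0$, the value $\mu_+$ does not depend on the sequence. This proves the main statement.

If $u$ is even, then $p=0$ and $g$ is the identity. The endpoint Strichartz estimates \cite{AP} give $e^{it\Delta}\eta^\sharp(0)\in L^2_t\cY$. Proposition \ref{prop:lin} with $\varphi=0$ then gives $\eta\in L^2_t\cY$, and hence $f\in L^2_t\cY'$. By the dual Strichartz estimates, $e^{-it\Delta}\eta^\sharp(t)$ converges in $L^2$, and its limit must be $u_+$. So the remainder tends to zero in $L^2$ as well as in $\cE$.
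\end{proof}

\section{The stable manifold}\label{sec:man}

With the notation of \eqref{unst}, put
\[
Z_\pm=\varphi_0\pm i\psi_0,\qquad \lambda_\pm(w)=\ip{\re w,\psi_0}\pm\ip{\im w,\varphi_0}.
\]
Then $\cL Z_\pm=\pm\nu Z_\pm$, $\lambda_\pm(Z_\pm)=1$ and $\lambda_\pm\circ\cL=\pm\nu\lambda_\pm$. Both functionals vanish on $\ker\cL$, which is the tangent space of $\cO$ at $Q$.

Let $B(w)=\ip{L_+\re w,\re w}+\ip{L_-\im w,\im w}$. The vector $\varphi_0$ is negative for $L_+$, so $L_+\geq0$ on $\psi_0^\perp$. By Theorem \ref{thm:spec}(i) and the usual compactness argument,
\begin{equation}\label{coer}
\norm w_{H^1}^2\lesssim B(w)+C\bigl(\lambda_+(w)^2+\lambda_-(w)^2\bigr)\qquad\text{for }w\perp\ker\cL .
\end{equation}
The following is the cone method of Bates and Jones \cite{BJ}; see also \cite{NS}. All norms are in $H^1$.

\begin{proof}[Proof of Theorem \ref{thm:man}]
\emph{Existence.} Near $\cO$, write $u=e^{i\theta}\pi_g(Q+w)$ with $w\perp\ker\cL$. Then $|\dot\theta-\omega|+|v|\lesssim\norm w$, and so
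\[
\dot\lambda_\pm=\pm\nu\lambda_\pm+O(\norm w^2).
\]
Conservation of $\cS_\mu$ and \eqref{coer} give $\norm w\lesssim\eps+|\lambda_+|+|\lambda_-|$. By continuity, as long as $|\lambda_+|\leq\eps$ we have $|\lambda_-|+\norm w\lesssim\eps$. In particular $\lambda_+$ crosses the levels $\pm\eps$ transversally and outward.

Initially $\lambda_+=a+O(\eps^2)$. The values $a\in[-2\eps,2\eps]$ for which $\lambda_+$ leaves $[-\eps,\eps]$ upward, or starts above it, form a relatively open set containing $2\eps$. The same holds downward, with $-2\eps$. These two sets are disjoint, so some $a$ belongs to neither. The corresponding solution is $C\eps$-trapped, and we take $\eps\ll\delta$.

\emph{Uniqueness and the Lipschitz bound.} The linear flow conserves $B$, and its component in $\ker\cL$ grows at most linearly. So \eqref{coer} gives $\norm{e^{t\cL}w}\lesssim(1+t)\norm w$ on $\ker\lambda_+$ for $t\geq0$. Hence, for a large fixed $t_0$, the map $e^{t_0\cL}$ sends the cone
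\[
\mathcal C=\{w:\norm w\leq2\norm{Z_+}\,|\lambda_+(w)|\}
\]
into a strictly narrower cone, and multiplies $\lambda_+$ by $e^{\nu t_0}\geq4$.

Let $u_1$ and $u_2$ be $\delta$-trapped. We view $w=u_2-u_1$ in the frame of a point of $\cO$ within $\delta$ of $u_1$. While $\norm w\leq\delta_1$, smoothness of the flow shows that $w$ evolves over time $t_0$ by $e^{t_0\cL}$, with a relative error that is small with $\delta+\delta_1$. Updating the frame preserves norms and changes $\lambda_+$ by a functional of small norm.

So if $w(0)\in\mathcal C\setminus\{0\}$, then $w$ remains in $\mathcal C$ at multiples of $t_0$, and $|\lambda_+(w)|$ at least doubles at each step. Eventually $\delta_1\leq\norm w\lesssim\delta_1$. But $w$ is within $2\delta$ of the difference of two points of $\cO$, and $\lambda_+$ vanishes on the tangent space. Thus $|\lambda_+(w)|\lesssim\delta_1^2+\delta$. For $\delta\ll\delta_1\ll1$, this contradicts $w\in\mathcal C$.

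Applied to trapped data $Q+z_i+a_iZ_+$, this gives
\[
\norm{Z_+}\,|a_1-a_2|\leq\norm{z_1-z_2}.
\]
So $\mathsf a(z)$ is unique and Lipschitz. Since $Q$ itself is trapped, $\mathsf a(0)=0$.
\end{proof}

\end{document}
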